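\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Dcr}{\mathrm{D}_{\mathrm{crys}}}
\newcommand{\chitop}{\chi_{\mathrm{top}}}
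\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{conjecture}{Shafarevich conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definitionintro}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Shafarevich finiteness without big monodromy]{Shafarevich finiteness for varieties with globally generated cotangent, without big monodromy}
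\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kr\"amer and Maculan proved the Shafarevich conjecture for varieties with globally generated cotangent bundle under an ampleness hypothesis and several numerical conditions. We give a shorter proof, which uses no Tannaka groups and needs none of these restrictions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a number field $K$ and a finite set $\Sigma$ of its primes. A smooth projective geometrically connected variety $Y$ is \emph{canonically polarized} if $\omega_Y$ is ample, and its \emph{Hilbert polynomial} is then $t\mapsto\chi(Y,\omega_Y^{\otimes t})$. Such a variety over $K$ has \emph{good reduction} if it has a \emph{good model}, meaning a smooth projective model over $\cO_{K,\Sigma}$ with relatively ample canonical bundle. Our subject is the following statement:

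\begin{conjecture}
The canonically polarized varieties over $K$ with good reduction and a given Hilbert polynomial form finitely many $K$-isomorphism classes.
\end{conjecture}

Faltings \cite{Fal83} settled the case of curves, together with the analogue for abelian varieties. Using the $p$-adic period maps of Lawrence and Venkatesh \cite{LV}, Lawrence and Sawin \cite{LS} treated hypersurfaces in abelian varieties. Kr\"amer and Maculan went on to subvarieties of high codimension with ample normal bundle \cite{KM23}, and then to varieties that are only unramified over their Albanese variety \cite{KM25}; see also \cite{Lu} for complete intersections. These proofs show that certain monodromy groups are as big as possible, which requires the determination of a Tannaka group of perverse sheaves \cite{LS,JKLM,KM25}. We show that the monodromy groups need not be determined.

\subsection{Intrinsic result}
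Our main result is the following:

\begin{theoremintro}\label{thm:A}
For every $P\in\bbQ[t]$, the canonically polarized varieties over $K$ with globally generated cotangent bundle, good reduction and Hilbert polynomial $P$ form finitely many $K$-isomorphism classes.
\end{theoremintro}

The main theorem of Kr\"amer and Maculan \cite[th.~B]{KM25} is this statement under four more hypotheses: the kernel of $\rH^0(Y,\Omega^1_Y)\otimes\cO_Y\to\Omega^1_Y$ is nonzero with ample dual (which forces $\omega_Y$ to be ample), one has $h^0(Y,\Omega^1_Y)\ge 2\dim Y+2$, an inequality between Euler characteristics holds on $Y\times Y$, and a topological Euler characteristic avoids certain powers of $2$.

\subsection{Extrinsic result}
Let $A$ be an abelian variety over $K$ with an ample line bundle $L$. Theorem~\ref{thm:A} easily gives the following, which contains \cite[th.~C]{KM25}:

\begin{theoremintro}\label{thm:B}
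Let $P\in\bbQ[t]$. Consider the pairs $(Y,f)$ where $Y$ is a canonically polarized variety over $K$ with good reduction, $f\colon Y\to A$ is unramified, and $\omega_Y\otimes f^*L$ has Hilbert polynomial $P$. Modulo isomorphisms of $Y$ and translations by $A(K)$, their number is finite.
\end{theoremintro}

\subsection{Nondensity of integral points}
Theorem~\ref{thm:A} comes from a statement about families over a field of characteristic zero.

\begin{definitionintro}
An \emph{admissible family} consists of a smooth geometrically connected variety $S$, a smooth projective morphism $\cY\to S$ with geometrically connected fibers of dimension $d\ge1$, and a morphism $f\colon\cY\to A$ to an abelian variety, such that for general $s$ the fiber $\cY_s$ is canonically polarized and $f_s\colon\cY_s\to A$ is unramified. It is \emph{constant up to translation} if the subvarieties $X_s=f(\cY_s)$, for the geometric points $s$ of some dense open subset of $S$, are translates of one another.
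\end{definitionintro}

For a variety $S$ over $K$, call a subset of $S(K)$ \emph{integral} if it consists of $\cO_{K,\Sigma'}$-points of a model of finite type of $S$, for some finite set $\Sigma'$.

\begin{theoremintro}\label{thm:C}
If an admissible family over $K$ is not constant up to translation, then no integral subset of $S(K)$ is Zariski dense in $S$.
\end{theoremintro}

\subsection{Factors of the monodromy}\label{sec:factors}
To state the geometric input, take an admissible family over $\bbC$ and put $g=\dim A$. Let $\Pi=\Hom(\rH_1(A,\bbZ),\Gm)$, a split torus over $\bbQ$. A character $\chi\in\Pi(\bbC)$ gives a rank one local system $L_\chi$ on $A$ and a representation $V_\chi=\rH^d(\cY_s,f^*L_\chi)$ of $\pi_1(S,s)$. For $r\ge1$ let $\cY^{(r)}\to\cY$ be the pullback of $[r]\colon A\to A$. The eigenspace decomposition for the action of $A[r]$ reads
\[
H\;:=\;\rH^d(\cY^{(r)}_s,\bbC)\;=\;\bigoplus_{\chi\in\Pi[r]}V_\chi .
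\]
Let $\fm_r\subset\End(H)$ be the Lie algebra of the Zariski closure of the monodromy. It is semisimple and a sub-Hodge structure (see section~\ref{sec:statement}). We call its simple ideals \emph{factors}. For a factor $\fg$ we use the following terms:
\begin{itemize}
\item $\fg$ is \emph{noncompact} if it is not purely of Hodge type $(0,0)$;
\item its \emph{support} $\supp\fg\subset\Pi[r]$ is the set of $\chi$ such that $\fg$ acts nontrivially on $V_\chi$;
\item its \emph{length} is the number of distinct sets $(\supp\fg)^a$ with $a\in(\bbZ/r\bbZ)^\times$.
\end{itemize}
These notions are preserved by parallel transport on $S$. Let $m$ be the square of the number of $d$-cells in a cell decomposition of $\cY_s$. Then $\dim\End(V_\chi)\le m$ for all $\chi$. Hence, whatever $r$ is,
\begin{equation}\label{eq:m}
\sum_{\fg\,:\,\chi\in\supp\fg}\dim\fg\;\le\;m\qquad\text{for each }\chi\in\Pi[r].
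\end{equation}

\begin{theoremintro}\label{thm:D}
Assume that the family is not constant up to translation. Then there is $\delta>0$ with the following property: for every $N$ and all sufficiently large $r$, at least $\delta r^{2g}$ characters lie in the support of a noncompact factor of $\fm_r$ of length $>N$.
\end{theoremintro}

\subsection{Comparison with earlier work}
The arithmetic framework is that of \cite{LV}. We take from there the small centralizers that come from long Frobenius orbits, the use of purity against nonsemisimple Galois representations, and the $p$-adic form of the Ax--Schanuel theorem. Twisting by torsion characters with long Frobenius orbits is the idea of Lawrence and Sawin \cite{LS}, and so is the use of generic vanishing to control monodromy invariants. The reductions in section~\ref{sec:AB} are close to those of \cite{KM23,KM25}.

The new point is to let the Galois group act on the Lie algebra $\fm_r$ instead of on cohomology. If this action is not semisimple, it preserves a solvable subalgebra. By the elementary lemma~\ref{lem:solvable}, the Hodge filtration is then in special position in a fixed proportion of the noncompact factors concerned. This works for all Dynkin types and all Hodge numbers. It replaces the estimates for semisimplifications in \cite{LS,KM23}, on which \cite{KM25} relies.

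As a result the soft theorem~\ref{thm:D} suffices. Its proof uses no convolution, no characteristic cycles and no classification of representations, so products, symmetric powers, spin groups, $E_6$ and $E_7$ need no separate treatment. We do not reprove the big monodromy and big Tannaka group criteria of \cite{KM25}, and no result of \cite{LS,JKLM,KM23,KM25} is used.

\subsection*{Conventions}
Varieties are quasiprojective, and \emph{dense} means Zariski dense. By spreading out, integral subsets remain integral on passing to a closed subvariety or to a Weil restriction, and the rational points above an integral subset under a proper morphism form an integral subset. By the Chevalley--Weil theorem, an integral subset lifts to an integral subset of any finite \'etale cover after a finite extension of $K$.

\section{Proof of theorems \ref{thm:A} and \ref{thm:B}}\label{sec:AB}

In this section we assume theorem~\ref{thm:C}.

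\subsection{Two standard facts}
The first fact describes the general fibers of an admissible family.

\begin{lemma}\label{lem:basic}
Let $Y$ be a canonically polarized complex variety and $f\colon Y\to A$ an unramified morphism to an abelian variety, with image $X$. Then $Y$ is a finite \'etale cover of the normalization $\tilde X$, the stabilizer of $X$ in $A$ is finite, and $\chitop(Y)\ne0$.
\end{lemma}

\begin{proof}
A dominant unramified morphism from a connected variety to a normal one is \'etale \cite[I.9.11]{SGA1}. A stabilizer of positive dimension would give a nonzero vector field on $\tilde X$, hence on $Y$, which is impossible as $\omega_Y$ is ample. Since $\Omega^1_Y$ is globally generated, a general global $1$-form has exactly $|\chitop(Y)|$ zeros. Finally, every global $1$-form on a canonically polarized variety has a zero \cite{Zha,PS}.
\end{proof}

\begin{lemma}\label{lem:forms}
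A $\bar K$-isomorphism class contains only finitely many $K$-isomorphism classes of canonically polarized varieties with good reduction.
\end{lemma}

\begin{proof}
An isomorphism between the generic fibers of two good models is defined in codimension one on the models, and so is its inverse. It therefore identifies their pluricanonical algebras and extends to the models. Now fix $Y_0$ with good reduction, and enlarge $\Sigma$ so that the finite group $G=\Aut(Y_{0,\bar K})$ acts faithfully on every geometric fiber of the model. Let $Y$ have good reduction and let $\alpha\colon Y_{0,\bar K}\to Y_{\bar K}$ be an isomorphism. If $\sigma$ lies in an inertia group outside $\Sigma$, then $\alpha^{-1}\circ\sigma(\alpha)\in G$ reduces to the identity, so it is trivial. Thus $\alpha$ is defined over an extension of degree $\le|G|$ unramified outside $\Sigma$. By Hermite's theorem one finite Galois extension $K'$ works for all $Y$, and $\rH^1(\Gal(K'/K),\Aut(Y_{0,K'}))$ is finite.
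\end{proof}

\subsection{Proof of theorem~\ref{thm:A}}
We may assume $d=\deg P\ge1$. After inverting finitely many primes, a fixed power of the canonical bundle is very ample, with no higher cohomology, on all fibers of the good models in question. This boundedness is also the starting point of \cite[\S4.1]{KM23} and \cite{KM25}; a proof is in appendix~\ref{sec:bounded}. Inverting more primes, we may assume that the base ring is principal. The varieties in the theorem then give an integral subset of the open subscheme of a Hilbert scheme that parametrizes smooth geometrically connected subvarieties of a projective space.

Suppose that the theorem fails. By lemma~\ref{lem:forms}, infinitely many of these points have pairwise nonisomorphic geometric fibers. Resolve a component of positive dimension of their Zariski closure. This gives a smooth projective family $\cY\to S$ over a smooth geometrically connected variety with $\dim S>0$, and a dense integral subset $\Xi\subset S(K)$ with pairwise nonisomorphic geometric fibers. The general fiber is canonically polarized with globally generated cotangent bundle, these conditions being open.

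Let $\cA\to S$ be the Albanese scheme, with some polarization. Its fibers over $\Xi$ have good reduction outside a fixed finite set. By Faltings \cite[Satz~6]{Fal83} they form finitely many isomorphism classes of polarized abelian varieties, so the map from $S$ to the coarse moduli space is constant. Replace $K$ by a finite extension, $S$ by a geometrically connected finite \'etale cover trivializing $\cA[3]$, and $\Xi$ by a dense integral set containing at most one lift of each point. Then $\cA=A\times S$ for an abelian variety $A$ over $K$.

Choose a zero-cycle $z$ of degree $q>0$ on the generic fiber $\cY_\eta$. The morphism $\cY_\eta\to A_\eta$ given by $y\mapsto q[y]-z$ is geometrically a translate of $q$ times an Albanese morphism, so it is unramified. A rational map from a smooth variety to an abelian variety is a morphism, so we obtain an admissible family $f\colon\cY\to A$. By theorem~\ref{thm:C} it is constant up to translation. By lemma~\ref{lem:basic}, the geometric fibers over a dense open subset of $S$ are then \'etale covers of a single variety $\tilde X$, of a degree determined by $P$. As $\pi_1(\tilde X)$ is finitely generated, there are only finitely many such covers. This contradicts the choice of $\Xi$.\qed

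\subsection{Proof of theorem~\ref{thm:B}}
By Matsusaka's theorem \cite{Mat72}, the polarized varieties $(Y,\omega_Y\otimes f^*L)$ form a bounded family. So the Hilbert polynomial of $Y$ takes finitely many values, and by theorem~\ref{thm:A} we may fix $Y$. The morphisms $f$ are then points of a scheme of finite type, hence they induce finitely many maps on first homology. Two of them that induce the same map differ by a constant, which lies in $A(K)$.\qed

\section{Proof of theorem \ref{thm:C}}\label{sec:C}

In this section we show that, for any smooth projective family, density of integral points bounds the number of noncompact factors per Frobenius orbit. We then deduce theorem~\ref{thm:C} from theorem~\ref{thm:D}.

\subsection{Statement}\label{sec:statement}
Let $S$ be a smooth geometrically connected variety of dimension $n$ over $\bbQ$, let $\cZ\to S$ be smooth and projective of relative dimension $d$, and let $\Xi\subset S(\bbQ)$ be an integral subset. Choose an even integer $\nu$ such that $\cZ\to S$ extends to a smooth projective morphism of smooth $\bbZ[1/\nu]$-schemes with locally free relative Hodge and de Rham cohomology, and such that $\Xi\subset S(\bbZ[1/\nu])$. Fix a prime $p\nmid\nu$ and an isomorphism $\bar\bbQ_p\simeq\bbC$, and put $\Gamma=\Gal(\bar\bbQ/\bbQ)$. For $s\in\Xi$ let
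\[
H^\et_s=\rH^d_\et(\cZ_{s,\bar\bbQ},\bar\bbQ_p),\qquad H^\dR_s=\rH^d_\dR(\cZ_s/\bbQ)\otimes\bar\bbQ_p .
\]
We use three standard results, as in \cite[\S\S2--3]{LV}.
\begin{enumerate}
\item[(a)] The $\Gamma$-module $H_s^\et$ is unramified and pure of weight $d$ outside $\nu p$, by the Weil conjectures. As $s$ varies, its semisimplification takes finitely many values, by Faltings' lemma \cite[lemma~2.3]{LV}.
\item[(b)] It is crystalline at $p$, and $\Dcr(H^\et_s)=H^\dR_s$ with its Hodge filtration $F$ and its crystalline Frobenius $\phi$ \cite{Fal89,Tsu}. Here $\Dcr$ is extended linearly to coefficients in $\bar\bbQ_p$. It is an exact tensor functor, strict for filtrations, and $\phi$ is linear because the base field is $\bbQ_p$. There are natural tensor isomorphisms
\begin{equation}\label{eq:comparison}
V\otimes_{\bar\bbQ_p}\mathrm{B}_\dR\;\simeq\;\Dcr(V)\otimes_{\bar\bbQ_p}\mathrm{B}_\dR .
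\end{equation}
On cohomology this is the de Rham comparison isomorphism, which exists for all smooth projective varieties and respects K\"unneth decompositions and morphisms over $\bar\bbQ_p$.
\item[(c)] If $s,o\in\Xi$ are congruent modulo $p$, parallel transport for the Gauss--Manin connection converges and gives an isomorphism $H^\dR_s\to H^\dR_o$ commuting with $\phi$ \cite{BO}.
\end{enumerate}

Let $H_s=\rH^d(\cZ_s(\bbC),\bbC)$, which is identified with $H^\dR_s$ by de Rham's theorem. Let $M_s\subset\GL(H_s)$ be the Zariski closure of the monodromy and $\fm_s$ its Lie algebra. By Deligne \cite[4.2.6, 4.2.9]{Del71}, the group $M_s^\circ$ is semisimple.

\begin{lemma}\label{lem:realizations}
The subspace $\fm_s\subset\End(H_s)$ is a sub-Hodge structure. There is a $\Gamma$-stable Lie subalgebra $\fm_s^\et\subset\End(H^\et_s)$ with $\Dcr(\fm_s^\et)=\fm_s$. The transport in \textup{(c)} carries $M_s$ to $M_o$.
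\end{lemma}

\begin{proof}
We use the argument behind Deligne's Principle~B \cite{Del82}. For $j\ge1$, choose a smooth projective compactification over $\bbQ$ of the $j$-th fiber power of $\cZ\to S$. In each cohomology theory, let $T_j\subset H_s^{\otimes j}$ be the image of its cohomology in degree $jd$ under restriction to $\cZ_s^j$ and K\"unneth projection. In Betti cohomology $T_j$ is the space of monodromy invariants, by the theorem of the fixed part \cite[4.1.1]{Del71}. Since $M_s$ is reductive and $H_s$ is self-dual, $M_s$ is the group fixing all $T_j$ pointwise \cite[prop.~3.1]{Del82}. Define $M_s^\et$ by the same rule in \'etale cohomology, and let $\fm_s^\et$ be its Lie algebra. The claims follow because the $T_j$ are sub-Hodge structures, are stable under $\Gamma$, correspond under \eqref{eq:comparison}, and consist of values of horizontal sections.
\end{proof}

We speak of factors and noncompact factors of $\fm_s$ as in section~\ref{sec:factors}. For a $\phi$-stable ideal $\fd\subset\fm_s$, put
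\begin{align*}
b(\fd)&=\text{the number of orbits of $\phi$ on the factors of $\fd$},\\
c(\fd)&=\text{the number of noncompact factors of $\fd$}.
\end{align*}

\begin{theorem}\label{thm:LV}
Suppose that all factors have dimension $\le m$, and put
\[ C=(dm+1)(m^2+n). \]
If $\Xi$ is dense in $S$, there is a point $s\in\Xi$ such that every $\Gamma$-stable ideal $\fh\subset\fm^\et_s$ satisfies $c(\Dcr\fh)\le C\cdot b(\Dcr\fh)$.
\end{theorem}

What matters is that $C$ depends neither on $p$ nor on $\dim H_s$.

\subsection{The period map}
Fix $o\in\Xi$ and let $\check D$ be the orbit of the Hodge filtration of $H_o$ under $M_o^\circ$. The Hodge decomposition is a grading of the semisimple Lie algebra $\fm_o$. It comes from an inner derivation, so every factor $\fg$ is graded and $F^0\fg$ is a parabolic subalgebra with nilradical $F^1\fg$. Thus
\[
\check D=\prod_\fg\check D_\fg ,
\]
where $\check D_\fg$ is the projective variety of filtrations of $\fg$ conjugate to the Hodge filtration under inner automorphisms. We have $\dim\check D_\fg>0$ if and only if $\fg$ is noncompact.

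The complex period map near $o$ takes values in $\check D$; see \cite{And} and \cite[\S1.2]{BT}. The Ax--Schanuel theorem of Bakker and Tsimerman \cite[th.~1.1]{BT}, applied to $S\times Z$, says: \emph{if $Z\subset\check D$ is a closed subvariety of codimension $>n$, then every irreducible analytic component of its preimage under the complex period map lies in a proper closed subvariety of $S_\bbC$.}

Let $\Xi_o\subset\Xi$ be the set of points congruent to $o$ modulo $p$. Transporting the Hodge filtration by (c) gives the $p$-adic period map $\Phi$. It is defined over the Tate algebra $R=\bbQ_p\langle z_1/p,\dots,z_n/p\rangle$, where the $z_i$ are \'etale coordinates centered at $o$ on the integral model. Its Taylor series at $o$ is that of the complex period map, so $\Phi$ also takes values in $\check D$. The next lemma and its proof follow \cite[\S9]{LV}.

\begin{lemma}\label{lem:AS}
If $Z\subset\check D$ is constructible of codimension $>n$, then $\Xi_o\cap\Phi^{-1}(Z)$ is not dense in $S$.
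\end{lemma}

\begin{proof}
Taking the closure and adding Galois conjugates, we may assume that $Z$ is closed and defined over $\bbQ_p$. Let $I\subset R$ be the ideal of $\Phi^{-1}(Z)$. As $R$ is Noetherian, it suffices to treat the zero set of one prime $\fp$ minimal over $I$. We may assume that this set contains a point $s\in\Xi_o$.

Up to the transport $H_s^\dR\to H^\dR_o$, the Taylor series of $\Phi$ at $s$ is that of the complex period map based at $s$. Apply the theorem of Bakker and Tsimerman to the finitely many components of the germ at $s$ of the complex preimage of $Z$. With the analytic Nullstellensatz, this gives a nonzero algebraic function $u$ with coefficients in $\bbC\simeq\bar\bbQ_p$ whose Taylor series at $s$ lies in the ideal generated by $I$. We can take $u$ regular on the generic fiber of an affine neighborhood of $o$ modulo $p$. Multiplying $u$ by its conjugates, we can also take it defined over $\bbQ_p$. Then $u\in R$, and $u\in\fp\hat R_s\cap R=\fp$ by faithful flatness of completion. So $u$ vanishes on the zero set of $\fp$.
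\end{proof}

\subsection{Solvable subalgebras}
For a subspace $\fu$ of a vector space with a filtration $F$, give $\fu$ the induced filtration and put
\[
\wt(\fu,F)=\sum_i i\cdot\dim\mathrm{gr}^i_F\,\fu .
\]

\begin{lemma}\label{lem:solvable}
Let $\fg$ be a noncompact factor and $\fu\subset\fg$ a nonzero solvable subalgebra. Then the $F\in\check D_\fg$ with $\wt(\fu,F)\ge0$ form a proper closed subset.
\end{lemma}

\begin{proof}
The subset is closed because each $\dim(\fu\cap F^i)$ is upper semicontinuous. Choose a Borel subalgebra $\fb\supset\fu$. If $F^0$ contains a Borel subalgebra opposite to $\fb$, then $F^1\cap\fb=0$. Hence $F^1\cap\fu=0$ for general $F$. The intersection of all the $F^0$ is a proper ideal of $\fg$, so it is zero. Hence $\fu\not\subset F^0$ for general $F$. Together these give $\wt(\fu,F)<0$ for general $F$.
\end{proof}

\begin{lemma}\label{lem:purity}
If $\fu\subset\End(H^\et_s)$ is $\Gamma$-stable, then $\wt(\Dcr\fu,F)=0$ for the Hodge filtration $F$.
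\end{lemma}

\begin{proof}
Call this integer $w$. The character $\det\fu$ is crystalline at $p$, so its product with the $w$-th power of the cyclotomic character is unramified at $p$. By class field theory over $\bbQ$ this product has finite order. Since $\det\fu$ is pure of weight zero, we get $w=0$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:LV}}
Suppose that for every $s\in\Xi$ some $\Gamma$-stable ideal $\fh_s$ violates the inequality. As $b$ and $c$ are additive, we may assume that $\Gamma$ permutes the factors of $\fh_s$ transitively.

Whenever $\Xi$ is split into finitely many parts, one of them is dense, and we may replace $\Xi$ by it. So we may assume that $\Xi=\Xi_o$, and that $\Dcr\fh_s$ is transported to the same ideal $\fd\subset\fm_o$ for all $s$. Transport commutes with $\phi$, and it preserves noncompactness since $\Phi(s)\in\check D$. Thus $b=b(\fd)$ and $c=c(\fd)$ satisfy $c>Cb$ and $b\ge1$, whence
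\begin{equation}\label{eq:codim}
\frac{c}{dm+1}-m^2b\;>\;n .
\end{equation}
The Zariski closure of the image of $\Gamma$ in $\Aut(\fh_s)$ has its Lie algebra inside $\Der(\fh_s)=\fh_s$. Let $\fr_s\subset\fh_s$ be the radical of this Lie algebra. We may assume that $\fr_s$ is either zero for all $s$ or nonzero for all $s$. In both cases we will find a constructible subset of $\check D$ of codimension $>n$ containing $\Phi(\Xi)$, contrary to lemma~\ref{lem:AS}.

\medskip
\emph{Case 1: $\fr_s=0$.} Then $\fh_s$ is a semisimple representation of every open subgroup of $\Gamma$. Pick a factor $\fg_s\subset\fh_s$ and let $\Gamma_s$ be its stabilizer, so that $\fh_s$ is induced from the $\Gamma_s$-module $\fg_s$. The fixed field of $\Gamma_s$ has degree $\le\dim\fm_o$ and is unramified outside $\nu p$, so by Hermite's theorem we may assume that $\Gamma_s$ is independent of $s$. As $\fg_s$ is a semisimple submodule of $\End(H^\et_s)$, by (a) we may assume that its isomorphism class is independent of $s$ too. By induction of representations, any two $\fh_s$ are then related by a $\Gamma$-equivariant linear isomorphism taking factors to factors.

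Apply $\Dcr$ and \eqref{eq:comparison}. The filtrations of $\fd$ given by the points $\Phi(s)$ lie in one orbit of the group of linear automorphisms of $\fd$ that commute with $\phi$ and permute the factors. Such an automorphism is determined by its restriction to one factor in each $\phi$-orbit, so this group has dimension $\le m^2b$. But $\prod_{\fg\subset\fd}\check D_\fg$ has dimension $\ge c$. Hence $\Phi(\Xi)$ lies in a constructible subset of codimension $\ge c-m^2b$, and this is $>n$ by \eqref{eq:codim}.

\medskip
\emph{Case 2: $\fr_s\ne0$.} Let $\fu_s$ be the sum of the projections of $\fr_s$ to the factors of $\fh_s$. It is $\Gamma$-stable, and by transitivity all the projections are nonzero. By \eqref{eq:comparison}, the transport of $\Dcr\fu_s$ has the form $\bigoplus_{\fg\subset\fd}\fu_\fg$ for nonzero solvable subalgebras $\fu_\fg\subset\fg$ with $\phi(\fu_\fg)=\fu_{\phi(\fg)}$. Lemma~\ref{lem:purity} gives
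\[
\sum_{\fg\subset\fd}\wt(\fu_\fg,\Phi(s))=0 .
\]
Only noncompact factors contribute. Each term is an integer $\le dm$, because the filtration of $\End(H_o)$ has its jumps in $[-d,d]$. If $c'$ of the $c$ noncompact factors give a nonnegative term, then $0\le c'dm-(c-c')$, that is, $c'\ge c/(dm+1)$.

For a fixed tuple $(\fu_\fg)$, lemma~\ref{lem:solvable} therefore confines $\Phi(s)$ to a closed subset of $\check D$ of codimension $\ge c/(dm+1)$. A tuple is determined by one member in each $\phi$-orbit, so the tuples form a variety of dimension $\le m^2b$. The union of these closed subsets is constructible, and it has codimension $>n$ by \eqref{eq:codim}.\qed

\subsection{Conclusion of the proof of theorem~\ref{thm:C}}
Suppose that $\Xi\subset S(K)$ is integral and dense. We may assume that over each point of $\Xi$ the fiber is canonically polarized and unramified over $A$.

We first reduce to $K=\bbQ$. Apply Weil restriction from $K$ to $\bbQ$ to $S$, $\cY$, $A$ and $f$. In the restriction of $S$, choose an irreducible component $T$ of the closure of $\Xi$ such that $\Xi\cap T$ is still dense in $S$, and pull the family back to a resolution $S'$ of $T$. Then $S'$ has a dense integral subset, so it is geometrically connected. The complex fibers of the new family are products of fibers of the conjugates of the old one, so the new family is admissible. It is not constant up to translation, because $S'_\bbC\to S_\bbC$ is dominant.

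So let $K=\bbQ$. Take $m$ from \eqref{eq:m}, $\delta$ from theorem~\ref{thm:D}, and $C$ from theorem~\ref{thm:LV}. By Bogomolov \cite{Bog}, the image of $\Gamma$ acting on the $3$-adic Tate module of $A$ contains an open subgroup of the homotheties. Fix $j\ge1$ such that it contains $a=1+3^j$. For every power $r$ of $3$, the subgroup of $(\bbZ/r\bbZ)^\times$ generated by $a$ has index $\le3^j$. Now make the following choices, in this order:
\begin{itemize}
\item an integer $N>3^jCm/\delta$;
\item a power $r$ of $3$ for which the conclusion of theorem~\ref{thm:D} holds;
\item an integer $\nu$ as in section~\ref{sec:statement} for $\cZ=\cY^{(r)}$, such that $A[r]$ extends to a finite \'etale group scheme over $\bbZ[1/\nu]$ acting on the model of $\cZ$;
\item by Chebotarev's theorem, a prime $p\nmid\nu$ whose Frobenius $\sigma$ acts on $A[r]$ as multiplication by $a$.
\end{itemize}
By \eqref{eq:m} all factors have dimension $\le m$. Let $s$ be the point given by theorem~\ref{thm:LV}.

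The translations $t_x$ by points $x\in A[r](\bar\bbQ)$ act on $H^\et_s$ and on $H^\dR_s$, compatibly with \eqref{eq:comparison}. So the factors of $\fm_s^\et$ have supports and lengths too, equal to those of the corresponding factors of $\fm_s$. The group $\Gamma$ moves supports by automorphisms of the group $\Pi[r]$, which preserve cardinality and length. Hence for each $i\ge1$ the ideal
\[
\fd_i\;=\;\text{the sum of the factors $\fg\subset\fm_s$ of length $>N$ with $|\supp\fg|=i$}
\]
is the image under $\Dcr$ of a $\Gamma$-stable ideal, and $c(\fd_i)\le C\,b(\fd_i)$.

Over the maximal unramified extension of $\bbQ_p$, each $t_x$ commutes with the semilinear Frobenius $\phi\otimes\sigma$. This means $\phi\,t_{ax}\,\phi^{-1}=t_x$, so $\phi$ raises supports to the power $a^{\pm1}$. Every $\phi$-orbit of factors of $\fd_i$ thus has at least $N/3^j$ elements. Writing $n_i$ for the number of factors of $\fd_i$, we obtain from theorem~\ref{thm:D} and \eqref{eq:m} that
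\[
\delta r^{2g}\;\le\;\sum_i i\,c(\fd_i)\;\le\;C\sum_i i\,b(\fd_i)\;\le\;\frac{3^jC}{N}\sum_i i\,n_i\;\le\;\frac{3^jCm}{N}\,r^{2g}.
\]
This contradicts the choice of $N$.\qed

\section{Proof of theorem \ref{thm:D}}\label{sec:D}

In this section we fix an admissible family over $\bbC$ that is not constant up to translation. We find a simple ideal in the monodromy of the generic character whose traces vary, and then specialize it to torsion characters. We use the generic vanishing theorem \cite{KW,Sch}: \emph{if $Q$ is a perverse sheaf on a complex abelian variety $B$, then $\rH^i(B,Q\otimes L_\chi)=0$ for all $i\ne0$ and all $\chi$ in a dense open subset of the character torus.}

\subsection{The generic character}\label{sec:generic}
Fix a general point $o\in S$ and put $\pi=\pi_1(S,o)$, a finitely generated group. Let $\Lambda=\bbZ[\rH_1(A,\bbZ)]$, and let $\bbF$ be an algebraic closure of its fraction field $\bbQ(\Pi)$. The tautological local system $L_\Lambda$ of $\Lambda$-modules on $A$ gives finitely generated $\Lambda$-modules $\rH^i(\cY_o,f^*L_\Lambda)$ with an action of $\pi$. Put
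\[
V=\rH^d(\cY_o,f^*L_\Lambda)\otimes_\Lambda\bbF .
\]
By finite generation, the eigenvalues of each $\gamma\in\pi$ on $V$ are integral over $\Lambda$. Applying this also to $\gamma^{-1}$ gives the same for the eigenvalues on $\End(V)$.

Over a dense open subset $U\subset\Pi$ all these modules are free, so they commute with specialization and $V$ specializes to $V_\chi$. As $f_o$ is finite, $f_{o*}\bbC[d]$ is perverse. By generic vanishing the modules with $i\ne d$ are zero over $U$. Hence $\dim V=|\chitop(\cY_o)|$, which is positive by lemma~\ref{lem:basic}.

Any finite amount of data over $\bbF$ spreads out over an integral $\bbQ$-variety $\Pi'$ \'etale over $U$. We write a subscript $x$ for specialization at $x\in\Pi'(\bbC)$, and $\chi(x)$ for the image of $x$ in $U$. Call $x$ \emph{torsion} if $\chi(x)$ is. The torsion points are dense in $\Pi'_\bbC$, are defined over number fields, and are permuted by $\Aut(\bbC)$. For torsion $x$, the representation $V_x=V_{\chi(x)}$ is a summand of the cohomology of a smooth projective family. So its algebraic monodromy group has semisimple identity component, and in particular $V_x$ is semisimple.

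It follows that $V$ is semisimple. Indeed, the splitting of a subrepresentation amounts to a finite system of linear equations, and such a system is solvable at the generic point if it is solvable on a dense subset. So the Zariski closure of $\pi$ in $\GL(V)$ is reductive. Let $G$ be its identity component, and let $\pi'\subset\pi$ be the preimage of $G$, a subgroup of finite index.

\subsection{Tensor products}
The next lemma is the only place where nonconstancy is used. The morphism $h$ in its proof is the Faltings--Zhang map, familiar from work on the Mordell--Lang and Bogomolov conjectures.

\begin{lemma}\label{lem:tensor}
Let $k>g$ and let $\bbL$ be a finite dimensional complex representation of $\pi'$. For general $(\chi_1,\dots,\chi_k)$ in the subtorus $\{\chi_1\cdots\chi_k=1\}\subset\Pi^k$ we have
\[
\Hom_{\pi'}(V_{\chi_1}\otimes\cdots\otimes V_{\chi_k},\bbL)=0 .
\]
\end{lemma}

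\begin{proof}
Passing to a finite \'etale cover, we may view $\bbL$ as a local system on $S$. The fundamental group of a dense open subset surjects onto that of $S$. So by lemma~\ref{lem:basic} we may assume that every $f_s$ is finite and every $X_s$ has finite stabilizer. Put $n=\dim S$. Let $Z$ be the $k$-th fiber power of $\cY\to S$, let $B$ be the quotient of $A^k$ by the diagonal, and let $h\colon Z\to B$ be induced by $f$. We claim that
\begin{equation}\label{eq:dim}
w:=\dim Z\times_BZ\;<\;kd+2n .
\end{equation}
A point of $Z\times_BZ$ consists of tuples $(y_i)\in\cY_s^k$ and $(y_i')\in\cY_{s'}^k$ with $f(y_i)=f(y_i')+a$ for some $a\in A$ independent of $i$. For fixed $(s,s',a)$, these points form a variety finite over $(X_s\cap(X_{s'}+a))^k$. The triples with $X_s\ne X_{s'}+a$ contribute dimension at most $2n+g+k(d-1)<kd+2n$. The triples with $X_s=X_{s'}+a$ form a constructible set with finite fibers over $S\times S$. Its image contains no dense open subset, as the family is not constant up to translation. So this set has dimension $<2n$, and \eqref{eq:dim} follows.

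Pull back the dual $\bbL^\vee$ to $Z$. The stalk of $R^ih_!\bbL^\vee$ vanishes unless the fiber of $h$ has dimension $\ge i/2$, so the support of this sheaf has dimension $\le w-i$. In other words, $Rh_!\bbL^\vee$ lies in perverse degrees $\le w$. The characters of $\pi_1(B)$ are the tuples $\underline\chi$ with product $1$. Generic vanishing and \eqref{eq:dim} therefore give
\[
\rH_c^{kd+2n}(Z,\bbL^\vee\otimes h^*L_{\underline\chi})=0
\]
for general $\underline\chi$. For general $\underline\chi$ all $\chi_i$ lie in $U$, so the fibers of $Z\to S$ have twisted cohomology only in degree $kd$. By Leray and K\"unneth the group above equals $\rH^{2n}_c(S,\bbL^\vee\otimes V_{\chi_1}\otimes\cdots\otimes V_{\chi_k})$, which is Poincar\'e dual to the space in the lemma.
\end{proof}

\subsection{A simple ideal that varies}

\begin{proposition}\label{prop:varies}
There are a simple ideal $\fg\subset\Lie G$ and an element $\gamma_0\in\pi'$ such that $\tr(\gamma_0\mid\fg)\notin\bar\bbQ$.
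\end{proposition}

\begin{proof}
Otherwise every $\gamma\in\pi'$ has all its eigenvalues on $\Lie G$ in $\bar\bbQ$. Let $W$ be an irreducible summand of $V$ under $G$. The weights of $\End(W)$ lie in the root lattice, so the ratios of the eigenvalues of $\gamma$ on $W$ lie in $\bar\bbQ$. As $\bar\bbQ^\times$ is divisible, we can write $\bbF^\times=\bar\bbQ^\times\times E$, and $E$ is torsion free. Let $\eta(\gamma)$ be the common $E$-component of the eigenvalues of $\gamma$ on $W$. Then $\eta$ is a character of $\pi'$, because $\eta^{\dim W}$ is the $E$-component of $\det W$. The irreducible representation $\bbL=W\otimes\eta^{-1}$ has its traces in $\bar\bbQ$, so it is defined over $\bar\bbQ$.

Spread out, and let $x$ vary in one connected component of $\Pi'_\bbC$. Then $\bbL\otimes\eta_x$ is a summand of $V_{\chi(x)}$ under $\pi'$, with $\bbL$ independent of $x$. For torsion $x$ the determinant of this summand has finite order, since the connected monodromy group is semisimple. After twisting $\bbL$ by $\eta_{x_0}$ for one torsion point $x_0$, we may thus assume that $\eta_x$ has finite order for all torsion $x$.

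Let $T$ be the closure of the image of the morphism
\[
x\longmapsto(\chi(x),\eta_x)\;\in\;\Pi\times\Hom(\pi',\Gm).
\]
It is an irreducible subvariety of a diagonalizable group, and its torsion points are dense. By Laurent's theorem \cite{Lau}, such a subvariety is the translate of a subtorus by a torsion point. Being a coset that dominates $\Pi$, it surjects onto $\Pi$.

Let $k>g$ be a multiple of the order of that torsion point, and let $T_k\subset T^k$ be the set of tuples with product $1$. Any $k-1$ of the coordinates identify $T_k$ with $T^{k-1}$. So $T_k$ is irreducible, and it surjects onto each factor $T$ and onto $\{\chi_1\cdots\chi_k=1\}$. At a general point $((\chi_i,\eta_i))_i$ of $T_k$, each $\bbL\otimes\eta_i$ is a summand of $V_{\chi_i}$. Then $\bbL^{\otimes k}$ is a summand of $V_{\chi_1}\otimes\cdots\otimes V_{\chi_k}$, contrary to lemma~\ref{lem:tensor}.
\end{proof}

Spread out $\fg\subset\End(V)$ over some $\Pi'$. Absolute irreducibility is an open condition, so we may assume that every $\fg_x\subset\End(V_{\chi(x)})$ is a simple Lie algebra on which $\pi'$ acts irreducibly.

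\begin{lemma}\label{lem:unbounded}
There are a torsion point $x_1$ and $\gamma_1\in\pi'$ with $|\tr(\gamma_1\mid\fg_{x_1})|>\dim\fg$.
\end{lemma}

\begin{proof}
Suppose not, and let $x$ be torsion. The traces of $\pi'$ on $\fg_x$ are algebraic integers in the number field $\bbQ(x)$. Their conjugates are traces at the conjugates of $x$, so they are bounded. Hence there are finitely many traces, and by Burnside's theorem the irreducible representation $\fg_x$ has finite image. By Jordan's theorem this image has an abelian subgroup of index bounded independently of $x$. As $\pi'$ is finitely generated, a single subgroup $\pi''$ of finite index acts through an abelian group on $\fg_x$ for all torsion $x$, hence also on $\fg$. This is absurd, since $\pi''$ is dense in $G$.
\end{proof}

\subsection{Conclusion of the proof of theorem~\ref{thm:D}}
Let $\chi\mapsto x(\chi)$ be the local analytic section of $\Pi'\to\Pi$ through $x_1$. In the compact torus of unitary characters, choose a small open ball $\cB$ around $\chi(x_1)$ such that
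\begin{equation}\label{eq:big}
|\tr(\gamma_1\mid\fg_{x(\chi)})|>\dim\fg\qquad\text{for all }\chi\in\cB .
\end{equation}
Let $2\delta$ be the normalized Haar measure of $\cB$, and put $\tau(\chi)=\tr(\gamma_0\mid\fg_{x(\chi)})$. By proposition~\ref{prop:varies} the holomorphic function $\tau$ is not constant. Neither is its restriction to $\cB$, since the compact torus is a real form of $\Pi(\bbC)$. So its level sets in $\cB$ have measure zero.

\emph{Each $\chi\in\cB\cap\Pi[r]$ lies in the support of a noncompact factor.} Put $x=x(\chi)$. By \eqref{eq:big} the image of $\pi'$ in $\Aut(\fg_x)$ is infinite. The Lie algebra of its Zariski closure is a nonzero $\pi'$-stable subspace of $\Der(\fg_x)=\fg_x$, so it is all of $\fg_x$. The action of $\fm_r$ on $\fg_x\subset\End(V_\chi)$ thus gives a $\pi'$-equivariant surjection $\fm_r\to\fg_x$. The ideal complementary to its kernel is a $\pi'$-stable factor $\fg(\chi)\simeq\fg_x$ whose support contains $\chi$. If $\fg(\chi)$ were of type $(0,0)$, the polarization would give an invariant definite Hermitian form on it, contradicting \eqref{eq:big}.

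\emph{Few of these factors have length $\le N$.} The group $\Aut(\bbC)$ acts on the coefficients of $H$. It commutes with $\pi$, permutes the factors of $\fm_r$, and raises supports to powers $a\in(\bbZ/r\bbZ)^\times$. Suppose that $\fg(\chi)$ has length $\le N$. By \eqref{eq:m}, at most $m$ factors have any given support, so $\fg(\chi)$ has at most $Nm$ conjugates. Hence $\tau(\chi)=\tr(\gamma_0\mid\fg(\chi))$ has degree $\le Nm$ over $\bbQ$. Moreover, $\tr(\gamma_0\mid\fg)$ satisfies a monic equation over $\Lambda$. Evaluating it at $\chi$ shows that $\tau(\chi)$ is an algebraic integer whose conjugates are bounded independently of $\chi$ and $r$. Therefore $\tau(\chi)$ lies in a finite set $E_N$ that does not depend on $r$.

The open set $\cB\smallsetminus\tau^{-1}(E_N)$ has measure $2\delta$. For large $r$ it thus contains at least $\delta r^{2g}$ points $\chi$ of $\Pi[r]$, and for each of them $\fg(\chi)$ is a noncompact factor of length $>N$.\qed

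\appendix

\section{Boundedness of the reductions}\label{sec:bounded}

For a canonically polarized variety $Y$, let $n(Y)$ be the least $n\ge1$ such that $\omega_Y^{\otimes j}$ is very ample and has no higher cohomology for all $j\ge n$. In characteristic zero, $n(Y)$ is bounded in terms of the Hilbert polynomial by Matsusaka's theorem \cite{Mat72}. In \cite{KM25} such a bound is quoted from \cite[\S4.1]{KM23} for arbitrary fields, and a reader who grants this may skip the appendix. We prove the case that we need. The second step is in the spirit of \cite{Mat70}.

\begin{proposition}
There is an integer $n_0$ such that $n(Y_0)\le n_0$ for every geometric fiber $Y_0$ of characteristic $>n_0$ of a good model of a variety $Y$ as in theorem~\ref{thm:A}.
\end{proposition}

\begin{proof}
\emph{Step 1: $Y_0$ is birational to a hypersurface of bounded degree.} By Matsusaka's theorem the varieties $Y_{\bar K}$ form a bounded family, and so do their Albanese morphisms, which are finite. Hence we can choose ample bundles on the Albanese varieties whose cubes pull back to ample bundles $L$, with the pairs $(Y_{\bar K},L)$ in a bounded family. So $e=c_1(L)^d$ is bounded, and there is an integer $t\ge1$ independent of $Y$ with
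\[
h^0(Y_{\bar K},L^{\otimes t})>\tfrac e2\tbinom{t+d}{d}.
\]
Work over a finite extension of $K$ where these data are defined. The Albanese variety has good reduction, the ample bundle extends to a relatively ample one on its model, and the Albanese morphism extends by the N\'eron property. Thus $L$ specializes to a globally generated bundle $L_0$ on $Y_0$. General sections of $L_0$ give a morphism $u\colon Y_0\to\bbP^d$ of degree $e$ with $u^*\cO(1)=L_0$.

Let $E$ be the field generated by the ratios of sections of $L_0^{\otimes t}$. Its degree $\rho$ over the function field of $\bbP^d$ divides $e$. The sections of $L_0^{\otimes t}$ are sections of $\mathcal E(t)$, where $\mathcal E=u_*\cO_{Y_0}\cap E$ is a coherent algebra of rank $\rho$. Pick a point of $\bbP^d$ where $\mathcal E$ is free. If a section of $\mathcal E(t)$ vanishes there to order $>t$, then the $i$-th coefficient of its characteristic polynomial is a form of degree $it$ vanishing to order $>it$. So the section is nilpotent, hence zero. This shows $h^0(Y_0,L_0^{\otimes t})\le\rho\binom{t+d}{d}$. Semicontinuity now gives $\rho>e/2$, so $\rho=e$. Thus $L_0^{\otimes t}$ maps $Y_0$ birationally onto a variety of degree $t^de$, and a general projection to $\bbP^{d+1}$ finishes this step.

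\emph{Step 2.} If the proposition fails, there are fibers $Y_i$ whose characteristics and whose invariants $n(Y_i)$ both tend to infinity. Kodaira vanishing on the generic fibers and semicontinuity give $h^0(Y_i,\omega^{\otimes j})\ge P(j)$ for all $j\ge2$. For each $i$, equality holds when $j$ is large.

By step 1 the $Y_i$ give points $t_i$ of a scheme of finite type over $\bbZ$ parametrizing hypersurfaces. Let $T$ be a minimal reduced closed subscheme containing $t_i$ for infinitely many $i$, and discard the other indices. Then $T$ is integral, its generic point $\eta$ has characteristic zero, and each nonempty open subset contains almost all $t_i$. Resolving the generic hypersurface and shrinking $T$, we get a smooth projective family $\cW\to T$ whose geometric fiber at $t_i$ is birational to $Y_i$. Plurigenera are birational invariants and the $t_i$ are dense, so $h^0(\cW_\eta,\omega^{\otimes j})\ge P(j)$ for all $j\ge2$.

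Fix one index $i$ and let $\cO$ be the local ring of $T$ at $t_i$. For all $j$ beyond some $j_0$, the $j$-th plurigenus at $t_i$ is $P(j)$, so by semicontinuity it equals the one at $\eta$. By Grauert's theorem $R_j=\rH^0(\cW_\cO,\omega^{\otimes j})$ is then free and commutes with base change. By Nakayama's lemma in each degree, the algebra $R=\cO\oplus\bigoplus_{j\ge j_0}R_j$ is finitely generated. So $\Proj R$ is flat and projective over $\cO$ with geometric closed fiber $Y_i$. It is therefore smooth with relatively ample canonical bundle, and its generic fiber is birational to $\cW_\eta$. Spreading out gives a family of canonically polarized varieties over a dense open subset of $T$, with geometric fibers birational to almost all the $Y_i$. Birational canonically polarized varieties are isomorphic, so $n(Y_i)$ is bounded, a contradiction.
\end{proof}

\end{document}
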